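# Beyond Hua's bound for cubes, and new restriction estimates for the cubic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $x_1^3+x_2^3+x_3^3=y_1^3+y_2^3+y_3^3$ has $O(N^{27/8+\varepsilon})$ solutions in $[1,N]^6$, improving Hua's exponent $7/2$. For the curve $(n,n^3)$ we prove the conjectured $L^p$ estimate for bounded coefficients when $p\ge 17/2$, and for $\ell^2$ coefficients when $p\ge 59/6$. We deduce a power-saving asymptotic formula for eight cubes, and an asymptotic formula for linear slices of diagonal cubics in nine variables.

## 1. Results

Write $e(x)=e^{2\pi ix}$, $\mathbb T=\mathbb R/\mathbb Z$, and
$$f(t)=\sum_{n=1}^Ne(n^3t),\qquad f_a(x,t)=\sum_{n=1}^Na_ne(nx+n^3t),\qquad I_p(a)=\int_{\mathbb T^2}|f_a|^p .$$
The notation $U\lesssim V$ means $U\ll_\varepsilon N^\varepsilon V$ for every $\varepsilon>0$. The two basic conjectures on these sums are
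$$\int_{\mathbb T}|f|^6\lesssim N^3,\qquad I_p(a)\lesssim N^{p/2-4}\|a\|_2^p\quad(p\ge8).$$
We do not prove either conjecture in full. We improve the known results on both.

### Sums of cubes

Hua's lemma of 1938 [Hua] gives $\int|f|^6\lesssim N^{7/2}$. To our knowledge this has been improved only by logarithms. Vaughan [V1] obtained the asymptotic formula for eight cubes with a logarithmic saving, later sharpened by Boklan [Bk]. Hooley [Ho] and Heath-Brown [HB] proved the conjecture assuming automorphy and the Riemann hypothesis for certain Hasse–Weil $L$-functions. The smaller exponents known for smooth variables [W1] do not apply to the unrestricted sum.

**Theorem 1.** We have $\int_{\mathbb T}|f|^6\lesssim N^{27/8}$.

Equivalently, if $r_s(n)$ counts representations of $n$ as a sum of $s$ positive cubes, then $\sum_{n\le x}r_3(n)^2\ll x^{9/8+\varepsilon}$. The previous exponent was $7/6$.

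### Bounded coefficients

For $a\equiv1$, Wooley [W2] proved $I_8\lesssim N^{13/3}$ and the sharp bound $I_9\lesssim N^5$. Maldague [M] recently proved $I_9(a)\lesssim N^{9/2}\|a\|_2\|a\|_\infty^8$.

**Theorem 2.** We have $I_{17/2}(a)\lesssim N^{17/4}\|a\|_2^{1/2}\|a\|_\infty^8$. If $|a_n|\le1$, then
$$I_8(a)\lesssim N^{21/5},\qquad I_p(a)\lesssim N^{p-4}\quad(p\ge17/2).$$

### Discrete restriction

Bourgain [Bo] proved $I_6(a)\lesssim\|a\|_2^6$. The conjecture for $I_p(a)$ was proved for $p\ge14$ by Hu and Li [HL], for $p\ge12$ by Lai and Ding [LD], and for $p\ge10$ by Hughes and Wooley [HW]. Lai and Wu [LW] proved $I_8(a)\lesssim N^{1/2-1/47500}\|a\|_2^8$. Maldague [M] proved a sharp high-amplitude eighth moment bound with $a$ measured in $\ell^4$.

**Theorem 3.** For all complex coefficients $a$:

1. $I_8(a)\lesssim|\operatorname{supp}a|^{1/2}\|a\|_2^8$.
2. The integral of $|f_a|^8$ over $\{|f_a|\ge3N^{1/4}\|a\|_2\}$ is $\lesssim\|a\|_2^8$.
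3. $I_8(a)\lesssim N^{17/37}\|a\|_2^8$, and $I_p(a)\lesssim N^{p/2-4}\|a\|_2^p$ for $p\ge59/6$.

### Diophantine consequences

**Corollary 4.** There is $\delta>0$ such that the following hold.

(a) With the usual singular series,
$$r_8(n)=\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\mathfrak S(n)n^{5/3}+O(n^{5/3-\delta}).$$

(b) Let $s\ge9$, and fix nonzero integers $c_i,d_i$ $(1\le i\le s)$. The system $\sum c_ix_i^3=\sum d_ix_i=0$ has $\mathcal CN^{s-4}+O(N^{s-4-\delta})$ integer solutions with $|x_i|\le N$. The constant $\mathcal C$ is positive if there are nonsingular solutions over $\mathbb R$ and every $\mathbb Q_p$.

Part (b) was known for $s\ge10$, by Brüdern and Robert [BR] and, with a power saving, Wooley [W2].

### Method and quoted results

A large moment forces many solutions whose variables are congruent modulo $q$, for every prime $q$ in a range. We count these solutions with $q$ as an additional variable. In Theorem 1 this produces a homogeneous quaternary quadratic form, whose zeros we cover by conics as in [BH2]. In Theorem 2 it produces pairs of planar points whose difference has a large common divisor. These are controlled by a larger sieve, in the spirit of Helfgott–Venkatesh [HV] and the determinant method.

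Lemmas 9 and 10 are congruence versions of the square function and high-low arguments in [GMW], [CDW] and [M]. The shifting of variables comes from [W2], and the graph in Section 5 comes from [LW].

Besides the divisor bound, the theorems use the following results. A *curve* is the zero set of a polynomial irreducible in $\mathbb Q[x,y]$.

**(Q1)** [VW, Lemma 3.5]. If $a,b,c$ are nonzero integers, then $ax^2+by^2=c$ has $O_\varepsilon((|abc|X)^\varepsilon)$ integer solutions with $|x|,|y|\le X$.

**(Q2)** [BH1, Theorem 6]. Let a ternary quadratic form have an integer matrix with determinant $\pm\Delta\neq0$, $\Delta>0$, and let $\Delta_0$ be the gcd of its $2\times2$ minors. The number of primitive zeros with $|y_i|\le R_i$, where $R_i\ge1$, is
$$\ll\tau(\Delta)\big(1+(R_1R_2R_3\Delta_0^{3/2}/\Delta)^{1/3}\big).$$

**(Q3)** A curve of degree $d$ contains $O_{d,\varepsilon}(X^{1/d+\varepsilon})$ integer points of $[-X,X]^2$ [BP]. It also contains $O(d^2X^{2/d}(\log X)^\kappa)$ such points, with absolute constants [BCN]. (If it is not absolutely irreducible, Bézout's theorem gives the bound $d^2$.)

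**(Q4)** [Bo, (8.37)]. The bound $I_6(a)\lesssim\|a\|_2^6$ holds, also with frequencies $|n|\le N$.

Throughout, $N$ is large, and all integers to which we apply the divisor bound have size $N^{O(1)}$.

## 2. Proof of Theorem 1

Put $K=N^{3/8}$ and $H=N/K$. Let $\mathcal Q$ be the set of primes in $(K,2K]$. Let $\mathcal T$ count the solutions of
$$3(h_1s_1^2+h_2s_2^2+h_3s_3^2)+(h_1^3+h_2^3+h_3^3)q^2=0\tag{1}$$
with $q\in\mathcal Q$, $0<|h_i|\le H$, $1\le s_i\le2N$ and $q\nmid s_i$. It suffices to prove
$$\int|f|^6\lesssim KN^3+K\mathcal T\qquad\text{and}\qquad\mathcal T\lesssim N^3.\tag{2}$$

**Step 1: reduction to $\mathcal T$.** Fix $q\in\mathcal Q$. Let $f_b$ be the part of $f$ with $n\equiv b\pmod q$, and put
$$F=\sum_{b\not\equiv0}f_b,\qquad g=\sum_{b\not\equiv0}|f_b|^2,\qquad G=g-\int g .$$
Then $G\ge-N$, and $G$ is the sum of $e((n^3-m^3)t)$ over $n\ne m$ with $n\equiv m\not\equiv0\pmod q$. The divisor bound gives $\int|F|^4\lesssim N^2$ and $\int G^2\lesssim NH$.

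Since $f_b(t+u/q)=e(ub^3/q)f_b(t)$, the function $g$ has period $1/q$, and the mean of $|F(t+u/q)|^2$ over $u\bmod q$ is at most $3g(t)$. Also $|F|^2\le qg$. Therefore
$$\int|F|^6\le2qN\int|F|^4+q^2\int_{g>2N}g^2|F|^2\le2qN\int|F|^4+3q^2\int_{g>2N}g^3 .$$
Where $g>2N$ we have $g\le2G$. Since $G^2(G+N)\ge0$ everywhere, the last integral is at most $8\int G^2(G+N)$. Hence
$$\int|F|^6\lesssim KN^3+K^2\int G^3 .$$

If $n-m=qh$ and $n+m=s$, then $n^3-m^3=qh(3s^2+q^2h^2)/4$. Thus $\sum_q\int G^3\le\mathcal T$. Each solution counted by $\int|f|^6$ is counted by $\int|F|^6$ for all but at most twelve $q\in\mathcal Q$. Averaging over $q$ proves the first part of (2).

**Step 2: square determinants.** For fixed $h=(h_1,h_2,h_3)$, equation (1) is a quadratic form in the primitive vector $(s_1,s_2,s_3,q)$. Its matrix and determinant are
$$M=\operatorname{diag}(3h_1,3h_2,3h_3,h_1^3+h_2^3+h_3^3),\qquad D=\det M.$$

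Suppose $D$ is a square, possibly zero. If $h_1+h_2\ne0$, then $h_3=\pm uv^2$ with $u\mid3h_1h_2(h_1^3+h_2^3)$. So there are $\lesssim H^{5/2}$ such $h$, including those with $h_1+h_2=0$.

Fix $h$ and $q$. By (Q1), all but at most one $s_3$ give $\lesssim1$ pairs $(s_1,s_2)$, and the exceptional value gives $O(N)$. The total contribution is $\lesssim H^{5/2}KN=N^{47/16}$.

From now on $D$ is not a square.

**Step 3: covering by conics.** By the pigeonhole principle modulo $q$, every solution satisfies
$$c_1s_1+c_2s_2+c_3s_3+c_4q=0$$
for a primitive $c\in\mathbb Z^4$ with
$$0<c_*:=\max_{i\le3}|c_i|\le(2K)^{1/3},\qquad|c_4|\ll L:=HK^{1/3}.$$
Since $q\nmid s_i$, at least two of $c_1,c_2,c_3$ are nonzero. By symmetry we may assume $c_2c_3\ne0$. The number of pairs $(h,c)$ is
$$O(H^3KL)=O(N^3).\tag{3}$$

Let $M_c$ be the matrix of the form restricted to the lattice $c^\perp\cap\mathbb Z^4$. If $M_c$ is singular, the restricted form has only one rational projective zero. Indeed, a second zero together with a vector in the radical would span a totally isotropic plane, forcing $D$ to be a square. By (3), these pairs contribute $O(N^3)$.

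Suppose $M_c$ is nonsingular, and define $\Delta,\Delta_0$ as in (Q2). Deleting a coordinate $i\le3$ with $|c_i|=c_*$ maps $c^\perp\cap\mathbb Z^4$ onto a lattice of determinant $c_*$. It maps our solutions into a symmetric box of volume $O(N^2K)$. By Minkowski's second theorem, their coordinates in a reduced basis satisfy $|y_i|\le R_i$ with $R_1R_2R_3\ll N^2K/c_*$. If some $R_i<1$, there are $O(1)$ primitive zeros. In all cases, (Q2) bounds their number by
$$\lesssim1+(N^2K/c_*)^{1/3}\Delta_0^{1/2}\Delta^{-1/3}.\tag{4}$$
The term $1$ is acceptable by (3).

**Step 4: summing the second term of (4).** Integral row and column operations reduce the bordered matrix $\begin{pmatrix}M&c\\c^T&0\end{pmatrix}$ to the direct sum of $M_c$ and a $2\times2$ identity matrix. So its determinant is $\pm\Delta$, and its $4\times4$ minors are divisible by $\Delta_0$.

Up to sign, these minors include $D$, $9h_1h_3c_2c_4$ and $9h_1h_2c_3c_4$. Consequently
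$$\Delta=|\alpha+27h_1h_2h_3c_4^2|,\qquad\Delta_0\le9|h_1|\gcd(h_3c_2,h_2c_3)\gcd(c_4,D),$$
where $\alpha$ does not depend on $c_4$. With $\rho=\max\{0,-\alpha/(27h_1h_2h_3)\}^{1/2}$, we have
$$\Delta\ge|h_1h_2h_3c_4|\cdot\big||c_4|-\rho\big|.$$

There are $O(1)$ values of $c_4$ with $c_4=0$ or $\big||c_4|-\rho\big|<1$. For these we use $\Delta_0^3\le\det(\operatorname{adj}M_c)=\Delta^2$. They contribute
$$\ll H^3\sum_{c_1,c_2,c_3}(N^2K/c_*)^{1/3}\ll H^3K(N^2K^{2/3})^{1/3}=N^3 .$$

For the remaining $c_4$, Cauchy–Schwarz gives
$$\sum_{c_4}\frac{\gcd(c_4,D)^{1/2}}{|c_4|^{1/3}\,\big||c_4|-\rho\big|^{1/3}}\le\Big(\sum_{c_4}\frac{\gcd(c_4,D)}{|c_4|^{2/3}}\Big)^{1/2}\Big(\sum_{c_4}\big||c_4|-\rho\big|^{-2/3}\Big)^{1/2}\lesssim L^{1/3}.$$
By the divisor bound, the sum of $\gcd(h_3c_2,h_2c_3)$ over $h_2,h_3,c_2,c_3$ is $\lesssim L^2$. Another application of Cauchy–Schwarz gives
$$\sum_{h,c_1,c_2,c_3}|h_1|^{1/6}|h_2h_3|^{-1/3}\gcd(h_3c_2,h_2c_3)^{1/2}\lesssim H^{7/6}K^{1/3}\cdot(HK)^{1/3}L=H^{5/2}K .$$
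These terms therefore contribute $\lesssim(N^2K)^{1/3}L^{1/3}H^{5/2}K=N^{143/48}$. This proves (2) and Theorem 1. ∎

## 3. A larger sieve in the plane

In this section $P\subset\mathbb Z^2\cap[-X,X]^2$ with $X\ge3$. Write $P/l$ for the partition of $P$ into residue classes modulo $l\mathbb Z^2$.

Let $\Phi(P)$ be the least value of $\sum\deg F_i$ over families of polynomials whose restrictions to $P$ form a basis of $\mathbb Q^P$. It is invariant under invertible rational affine maps. Expanding a determinant shows that the minimum is attained by monomials. Hence $\Phi(P)\gg|P|^{3/2}$ if $|P|\ge2$, while $\Phi$ vanishes on singletons.

**Lemma 5.** $\displaystyle\sum_{l\ge1}\sum_{C\in P/l}\Phi(C)\ll_\varepsilon X^\varepsilon\Phi(P)$.

*Proof.* Let $D(P)$ be the gcd of all $|P|\times|P|$ determinants $\det(F_i(z))_{z\in P}$ with $F_i\in\mathbb Z[x,y]$. Then $1\le D(P)\le|P|!\,X^{\Phi(P)}$, so $\log D(P)\ll\Phi(P)\log X$.

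Fix a prime $p$. Laplace expansion shows that $\prod_{C\in P/p}D(C)$ divides $D(P)$. Write $C=z_0+pC'$ and expand each $F_i(z_0+pw)$ in monomials $w^\alpha$. Every determinant for $C$ is then an integer combination of the numbers
$$p^{\sum|\alpha_i|}\det(w^{\alpha_i})_{w\in C'}.$$
Such a number vanishes unless $\sum|\alpha_i|\ge\Phi(C')=\Phi(C)$. Thus $p^{\Phi(C)}D(C')$ divides $D(C)$. Iterating gives
$$v_p(D(P))\ge\sum_{j\ge1}\sum_{C\in P/p^j}\Phi(C).$$
Summing over $p$, we obtain, for an absolute constant $c\geq1$,
$$\sum_{m\text{ a prime power}}\ \sum_{C\in P/m}\Phi(C)\le c\,\Phi(P)\log X .$$

Let $S_r$ be the part of the sum in the lemma where $l$ has $r$ distinct prime factors. Applying the last inequality inside each residue class gives $rS_r\le cS_{r-1}\log X$. Only $l\le2X$ contribute, so $r\le r_0$ with $r_0=o(\log X)$. For $0<\varepsilon<1$,
$$\sum_rS_r\le\Phi(P)\sum_{r\le r_0}\frac{(c\log X)^r}{r!}\le(c/\varepsilon)^{r_0}X^\varepsilon\Phi(P)\ll_\varepsilon X^{2\varepsilon}\Phi(P).\qquad∎$$

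**Lemma 6.** Let $0<\eta<1$ and $B\ge|P|^{1/2}$. If every curve of degree at most $1/\eta$ contains at most $B$ points of $P$, then $\Phi(P)\ll_\eta X^{2\eta}B|P|$.

*Proof.* We may assume $P$ is nonempty. By (Q3), a curve of degree $d>1/\eta$ contains
$$\ll_\eta\min(|P|,d^2X^{4\eta})\le dX^{2\eta}B$$
points of $P$. So there is an integer $m\ll_\eta X^{2\eta}B$ with $m^2\ge|P|$ such that every curve, of any degree $d$, contains at most $dm$ points of $P$.

Choose a squarefree polynomial $F=\prod F_i$ of degree at most $2m$ vanishing on $P$, with $F_i$ irreducible of degree $d_i$. Modulo $F_i$, the polynomials of degree at most $2m$ form a space of dimension $d_i(2m+(3-d_i)/2)>d_im$. Hence some $G_i$ of degree at most $2m$ vanishes on $P\cap\{F_i=0\}$ and is not divisible by $F_i$. Then $G=\sum G_iF/F_i$ vanishes on $P$, has degree at most $4m$, and is coprime to $F$.

Homogenize $F$ and $G$, and choose a rational linear form $\ell$ vanishing at none of their common projective zeros. Their restrictions to $\ell=0$ are coprime binary forms, so they generate all binary forms of degree at least $6m$. Thus every ternary form of degree $k\ge6m$ agrees on $P$ with $\ell$ times a form of degree $k-1$.

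The dimension of the space of restrictions to $P$ is therefore constant from degree $6m$ onward, and so equals $|P|$. Hence $\Phi(P)\le6m|P|$. ∎

Fix $M\ge1$. Define the *height* of $v\in\mathbb Z^2\setminus\{0\}$ to be $\max(|v_1|,|v_2|/M)/\gcd(v_1,v_2)$. Let $\Pi(K)$ count ordered pairs of distinct points of $P$ whose difference has height at most $K$.

**Lemma 7.** For $K\ge K_0\ge1$,
$$\frac{\Pi(K)}K\ll_\varepsilon X^\varepsilon\,\frac{\Phi(P)+\Pi(K_0)}{K_0}.$$

*Proof.* Put $R=\lceil K/K_0\rceil$. An *$l$-cell* is the intersection of a class in $P/l$ with a rectangle
$$[ulK,(u+2)lK)\times[vlKM,(v+2)lKM),\qquad u,v\in\mathbb Z.$$
Each point lies in four $l$-cells. A pair counted by $\Pi(K)$, whose difference has gcd $l$, lies in a common $l$-cell.

The cells $S$ with $2\le|S|\le18R^2$ contribute
$$\ll R\sum_S|S|^{3/2}\ll R\sum_l\sum_{C\in P/l}\Phi(C)\ll RX^\varepsilon\Phi(P).$$

Now let $|S|>18R^2$ and $2R\le j<3R$. The cell meets at most $j^2$ classes modulo $jl$. It therefore contains at least $|S|^2/j^2-|S|\ge|S|^2/(2j^2)$ ordered pairs of distinct points congruent modulo $jl$. Their differences have height at most $2K/j\le K_0$.

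On summing over $j$, $l$ and $S$, each pair occurs $O(X^\varepsilon)$ times, because $jl$ divides its difference. Hence the large cells satisfy $\sum|S|^2\ll RX^\varepsilon\Pi(K_0)$. ∎

## 4. Proof of Theorem 2

For $M,K\ge1$ consider the family of integer polynomials
$$\mathcal F(M,K)=\{\phi(n)=An^3+Bn^2:\ \gcd(A,B)=1,\ 1\le A\le K,\ |B|\le KM\}.$$
Given an integer $d\ge1$, a *chord* is a pair $(n,m)$ of distinct integers in $[1,M]$ with $d\mid n-m$. Define the real function
$$G(x,t)=\sum_{\text{chords}}e\big((n-m)x+(\phi(n)-\phi(m))t\big),$$
and put
$$E(\phi,M,d)=\int_{\mathbb T^2}G^4,\qquad Y(M,d,K)=\frac{d^2}{KM^5}\sum_{\phi\in\mathcal F(M,K)}E(\phi,M,d).$$
All parameters will be $N^{O(1)}$. Passing to progressions will decrease $M$ but increase $K$. The first lemma brings $K$ down again.

**Lemma 8.** For $K\ge K_0\ge1$,
$$Y(M,d,K)\lesssim K+(M/d)^{1/2}K_0^{-1}+Y(M,d,K_0).$$

*Proof.* Put $H=M/d$. We may assume $H\ge1$. For a pair of chords write $n_i-m_i=dh_i$ and $n_i+m_i=s_i$, and define the integers
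$$j=h_1+h_2,\qquad z_1=\sum_{i=1}^2h_is_i,\qquad z_2=\frac14\sum_{i=1}^2h_i(3s_i^2+d^2h_i^2).$$
This pair contributes the frequency $d(j,Bz_1+Az_2)$ to $G^2$. Put $\sigma=s_1-s_2$. Split $G^2=U_0+U_1+U_2$, where $U_0$ contains the pairs with $j=0$, and $U_1$ contains those with $j\ne0$ and $\sigma=\pm dj$.

In $U_0$, the second coordinate of the frequency is $dh_1\sigma(3A(s_1+s_2)+4B)/4$. It vanishes for $O(HM)$ pairs and takes each nonzero value $\lesssim1$ times.

In $U_1$ we have $m_1=n_2$ or $m_2=n_1$, so the frequency is that of a single chord. There are $O(HM)$ such frequencies, each occurring $O(H)$ times. Thus
$$\|U_0\|_2^2+\|U_1\|_2^2\lesssim H^2M^2 .$$

For $0<|j|\le2H$, let $P_j$ be the set of points $(z_1,z_2)$ arising in $U_2$. It does not depend on $\phi$. With $X=6HM^2$ we have $P_j\subset[-X,X]^2$ and $|P_j|\le X$. The identities
$$4jz_2-3z_1^2-d^2j^4=3h_1h_2(\sigma-dj)(\sigma+dj)\ne0,\qquad z_1=h_1\sigma+js_2$$
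show that each point of $P_j$ arises $\lesssim1$ times.

We claim that every line contains $\lesssim M$ points of $P_j$. For a vertical line, fix $s_2$ and apply the divisor bound to $h_1\sigma=z_1-js_2$. The right side vanishes for at most one $s_2$, which gives $O(H)$ points.

A nonvertical line through two points of $P_j$ has an equation $\beta z_1+\alpha z_2=\mu$, with integers of size $N^{O(1)}$ and $\alpha\ne0$. Completing squares gives
$$\sum_{i=1}^2h_i(3\alpha s_i+2\beta)^2=12\alpha\mu+4\beta^2j-3\alpha^2d^2(j^3-3jh_1h_2).$$
The right side vanishes for at most two $h_1$, each giving $O(M)$ solutions. Every other $h_1$ gives $\lesssim1$ solutions by (Q1). This proves the claim.

By (Q3), a curve of fixed degree at least two contains $\lesssim X^{1/2}$ points of $P_j$. Since $M\le X^{1/2}$, Lemma 6 with arbitrarily small $\eta$ yields
$$\Phi(P_j)\lesssim H^{3/2}M^3 .$$

Two points of $P_j$ give the same frequency exactly when their difference is parallel to $(A,-B)$, a vector of height $\max(A,|B|/M)$. Let $\Pi_j$ be the counting function of Lemma 7 for $P_j$. Since $|\mathcal F(M,K)|\ll K^2M$, the preceding estimates give
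$$Y(M,d,K)\lesssim K+\frac{\sum_j\Pi_j(K)}{KH^2M^3},\qquad\frac{\sum_j\Pi_j(K_0)}{K_0H^2M^3}\lesssim1+Y(M,d,K_0).$$
The term $1$ accounts for the $\lesssim H^2M^3$ pairs on vertical lines. Lemma 7 completes the proof. ∎

**Lemma 9.** Let $\phi\in\mathcal F(M,K)$, and let $d$ be a product of $k\ge0$ distinct primes greater than $3$. Let $F=\sum_{n\le M}a_ne(nx+\phi(n)t)$ with $|a_n|\le1$. Then
$$\int_{|F|^2\ge2d\|a\|_2^2}|F|^8\le16\cdot3^kd^2E(\phi,M,d).$$

*Proof.* Let $F_b$ be the part of $F$ with $n\equiv b\pmod d$, and put $g=\sum_b|F_b|^2$. Then $|F|^2\le dg$, and $g$ is invariant under $d^{-1}\mathbb Z^2$.

Modulo a prime $q\mid d$, the congruences $b_1+b_2\equiv b_3+b_4$ and $\phi(b_1)+\phi(b_2)\equiv\phi(b_3)+\phi(b_4)$ imply
$$(b_1-b_3)(b_1-b_4)(3A(b_1+b_2)+2B)\equiv0.$$
The last factor vanishes for at most one value of $b_1+b_2$. Hence, for any coefficients $c_b$,
$$q^{-2}\sum_{u,v\bmod q}\Big|\sum_{b\bmod q}c_b\,e\Big(\frac{ub+v\phi(b)}q\Big)\Big|^4\le3\|c\|_2^4 .$$
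By the Chinese remainder theorem and Minkowski's inequality, the same holds modulo $d$ with constant $3^k$. So the mean of $|F|^4$ on each coset of $d^{-1}\mathbb Z^2$ is at most $3^kg^2$.

Put $\Omega=\{g\ge2\|a\|_2^2\}$. The integral in the lemma is at most
$$d^2\int_\Omega g^2|F|^4\le3^kd^2\int_\Omega g^4\le16\cdot3^kd^2\int(g-\|a\|_2^2)^4 .$$
By orthogonality and $|a_n|\le1$, the last integral is at most $E(\phi,M,d)$. ∎

**Lemma 10.** Let $4\le J\le M$, and let $\mathbb E_q$ denote the average over primes $q\in(J,2J]$. With $M'=2M/J$,
$$\mathbb E_q\,Y(M,qd,K)\lesssim Y(M',d,4JK)+Y(M',d,4K).$$

*Proof.* Fix $\phi$ and $q$. Split the function $G$ for $(\phi,M,qd)$ as $\sum_{-q<b\le0}G_b$, according to the common residue $b$ of the ends of a chord.

Substitute $n=b+qn'$, so that $1\le n'\le M'$. The terms of degree at least two in $\phi(b+qn')$ are
$$q^2\big(qAn'^3+(3Ab+B)n'^2\big).$$
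Let $\phi_{q,b}$ be this polynomial divided by the gcd of its coefficients. Orthogonality gives $\int G_b^4\le E(\phi_{q,b},M',d)$.

For $0\le c<q$, let $V_c$ be the set of $\xi\in\mathbb Z^2$ such that, for some $0\le i\le\log_qM$, we have $q^i\,\|\,\xi_1$ and $\xi_2\equiv c\xi_1\pmod{q^{i+1}}$. These sets are disjoint. The frequencies of $G_b$ lie in $V_c$ with $c\equiv\phi'(b)\pmod q$, and each $c$ arises from at most two $b$.

For each $i$, the corresponding part of $V_c$ is a subgroup of $\mathbb Z^2$ with the subgroup $q^{i+1}\mathbb Z^2$ removed. So the Fourier projection $\pi_c$ onto $V_c$ has norm $O(\log N)$ on $L^\infty$.

The map $(u_c)\mapsto\sum\pi_cu_c$ thus has norm at most $1$ from $\ell^2L^2$ to $L^2$, and norm $\lesssim q$ from $\ell^\infty L^\infty$ to $L^\infty$. By Riesz–Thorin its norm from $\ell^4L^4$ to $L^4$ is $\lesssim q^{1/2}$. Hence
$$E(\phi,M,qd)\lesssim J^2\sum_bE(\phi_{q,b},M',d).$$

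Now sum over $\phi$ and $q$, distinguishing two cases.

- If $q\nmid3Ab+B$, then $\phi_{q,b}$ has coefficients $(qA,3Ab+B)$ and lies in $\mathcal F(M',4JK)$. Each polynomial arises $\lesssim J$ times, since $q$ divides its leading coefficient and $(q,b)$ then determines $\phi$.
- If $q\mid3Ab+B$, then $\phi_{q,b}$ has coefficients $(A,(3Ab+B)/q)$ and lies in $\mathcal F(M',4K)$. Each polynomial arises $O(J^2)$ times.

There are $\gg J/\log J$ primes $q$, so
$$\mathbb E_qY(M,qd,K)\lesssim\frac{J^4d^2}{KM^5}\Big(\sum_{\psi\in\mathcal F(M',4JK)}E(\psi,M',d)+J\sum_{\psi\in\mathcal F(M',4K)}E(\psi,M',d)\Big).$$
This is the stated bound. ∎

**Proposition 11.** If $|a_n|\le1$ and $\Lambda\ge2$, then
$$\int_{|f_a|^2\ge\Lambda\|a\|_2^2}|f_a|^8\lesssim N^{17/4}\Lambda^{-1/4}.$$

*Proof.* We may assume $\Lambda\le N$. Fix a small $\delta>0$, on which constants may depend, and let $J\asymp N^\delta$ be a power of two. Take $k\ge0$ maximal with $2(2J)^k\le\Lambda$. Then $k\ll1$ and $J^k\gg\Lambda/J$.

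Choose a power of two $K_0\ge2$ with $K_0\asymp(N/J^k)^{1/4}$, and put
$$Z(M,d)=\sum_{K=1,2,4,\dots,K_0}Y(M,d,K).$$
For $M\ge J$, Lemmas 10 and 8 give
$$\mathbb E_qZ(M,qd)\lesssim JK_0+\Big(\frac M{Jd}\Big)^{1/2}K_0^{-1}+Z(2M/J,d).\tag{5}$$

Let $F$ be the sum in Lemma 9 with $a\equiv1$. The substitution $y=3An+B$ gives $27A^2\phi(n)=y^3-3B^2y+2B^3$, so (Q4) implies $\int|F|^6\lesssim M^3$. By Lemma 9,
$$E(\phi,M,1)\le\int|F|^8\lesssim qM^4+q^2E(\phi,M,q).$$
Consequently
$$Z(M,1)\lesssim JK_0+\mathbb E_qZ(M,q).\tag{6}$$

Choose $q_1,\dots,q_k$ independently and uniformly from the primes in $(J,2J]$, and set $M_i=2N(2/J)^i$. Applying (5) $k$ times gives
$$\mathbb E\,Z(2N,q_1\cdots q_k)\lesssim JK_0+Z(M_k,1).$$
Here the middle term of (5) is always $O(K_0)$, because $M/(Jd)\ll N/J^k$.

For $i\ge k$ with $M_i\ge J$, (6) and (5) likewise give $Z(M_i,1)\lesssim JK_0+Z(M_{i+1},1)$. After $O(1/\delta)$ steps we have $M_i<J$, and the trivial bound $E\le M_i^8$ gives $Z(M_i,1)\ll J^4K_0$. Hence
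$$\mathbb E\,Z(2N,q_1\cdots q_k)\lesssim J^4K_0.$$
The primes are distinct with probability $1-o(1)$. So some squarefree $d=q_1\cdots q_k\le\Lambda/2$ satisfies $Z(2N,d)\lesssim J^4K_0$.

For each integer $0\le y\le N$, shifting the variables by $y$ gives
$$E(n^3,N,d)\le E(n^3-3yn^2,2N,d).$$
These polynomials lie in $\mathcal F(2N,2)$. Averaging over $y$,
$$d^2E(n^3,N,d)\ll N^4Z(2N,d)\lesssim J^5N^{17/4}\Lambda^{-1/4}.$$
Apply Lemma 9. Since $\delta$ is arbitrary, the proposition follows. ∎

To prove Theorem 2, normalize $\|a\|_\infty=1$. By Proposition 11, each dyadic range $|f_a|^2\asymp\Lambda\|a\|_2^2$ with $2\le\Lambda\le N$ contributes $\lesssim N^{17/4}\|a\|_2^{1/2}$ to $I_{17/2}$. The remaining set contributes $O(\|a\|_2^{17/2})=O(N^4\|a\|_2^{1/2})$. Larger $p$ follow from $|f_a|\le N$.

Finally, (Q4) and Proposition 11 give $I_8(a)\lesssim\Lambda N^4+N^{17/4}\Lambda^{-1/4}$. Take $\Lambda=N^{1/5}$. ∎

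## 5. Proof of Theorem 3

Coefficients smaller than $\|a\|_2/N$ contribute at most $\|a\|_2$ to $|f_a|$. The others fall into $O(\log N)$ dyadic ranges. For parts 1 and 3 we may therefore assume that $1/2<|a_n|\le1$ on $S=\operatorname{supp}a$.

### Part 1

Put $\gamma(b)=(b,b^3)$, $T=\gamma(S)+\gamma(S)+\gamma(S)$ and $n=|S|^3$. The identity
$$(b+c+d)^3-b^3-c^3-d^3=3(b+c)(c+d)(d+b)$$
shows that each point of $T$ has $\lesssim1$ representations.

Join two points of $T$ if their difference is $\gamma(b)-\gamma(c)$ with distinct $b,c\in S$. The difference determines $b$ and $c$. Let $\mathcal E(U,W)$ count adjacent pairs in $U\times W$. By orthogonality,
$$I_8(a)\lesssim|S|^4+\mathcal E(T,T).$$
It suffices to show that $\mathcal E(T,T)\lesssim n^{3/2}$.

A common neighbour of two distinct points on a vertical line gives a factorization $3h(b-b')(b+b'+h)$ of their vertical difference. So they have $\lesssim1$ common neighbours. Apply $k\le1+\sqrt{k(k-1)}$ to the number of neighbours in $U$ of each $w\in W$. Cauchy–Schwarz then gives, as in [LW],
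$$\mathcal E(U,W)\lesssim|W|+|U||W|^{1/2}\qquad\text{if $U$ lies on a vertical line.}\tag{7}$$

Let $P\subset T$. An edge with horizontal displacement $h>0$ lies within a class $C\in P/h$. Apply (7) to the pairs of columns of $C$ at distance $h$. This shows that $C$ contains $\lesssim|C|^{3/2}$ such edges, and it contains none if $|C|=1$. By Lemma 5,
$$\mathcal E(P,P)\lesssim\Phi(P).\tag{8}$$

Fix $0<\eta<1$. While some curve of degree at most $1/\eta$ contains more than $\max(n^{1/2},\eta^{-2})$ of the remaining points of $T$, remove all remaining points on it. This produces sets $T_1,\dots,T_m$ on curves $Z_1,\dots,Z_m$, with $m\le n^{1/2}$, and a remainder $P$. By (8) and Lemma 6,
$$\mathcal E(P,P)\lesssim N^{6\eta}n^{3/2}.$$

If $Z_i$ is a vertical line, (7) gives $\mathcal E(T_i,T)\lesssim n+|T_i|n^{1/2}$. These bounds sum to $O(n^{3/2})$.

Otherwise, $Z_i$ has a defining polynomial $F\in\mathbb Z[x,y]$ with coefficients of size $N^{O_\eta(1)}$. This follows from Cramer's rule, since by Bézout's theorem $T_i$ determines $F$ up to a scalar. Consider the neighbours in $T_i$ of a point $w$.

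- If $w$ lies in $P$ or in a later set $T_j$, then $F(w)\ne0$. A neighbour at horizontal displacement $h$ is congruent to $w$ modulo $h$, so $h\mid F(w)$. Each $h$ gives at most $1/\eta$ points of $Z_i$. Hence there are $\lesssim1$ such neighbours.
- If $w\in T_i$, then $F(w+\gamma(b)-\gamma(c))$ is a nonzero polynomial in $(b,c)$, because the Jacobian of $\gamma(b)-\gamma(c)$ is not identically zero. It has $O_\eta(|S|)$ zeros in $S^2$.

These edges number $\lesssim mn+n|S|\ll n^{3/2}$. Since $\eta$ is arbitrary, part 1 follows.

### Part 2

We refine the slice-energy argument of [M]. Normalize $\|a\|_2=1$ and write
$$|f_a|^2=1+\sum_{0<|h|<N}c_h(t)e(hx),\qquad r_h=\int|c_h|^2=\sum_n|a_{n+h}a_n|^2.$$
Then $\sum r_h\le1$. For dyadic $\rho\in[1/N,1]$ let $\mathcal H_\rho=\{h:\rho/2<r_h\le\rho\}$, placing all remaining $h$ in the class with the smallest $\rho$. Thus $|\mathcal H_\rho|\ll1/\rho$. Put
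$$u_\rho=\sum_{h\in\mathcal H_\rho}c_h(t)e(hx),\qquad S_\rho=\sum_{h\in\mathcal H_\rho}|c_h|^2,\qquad\mu_\rho=\int S_\rho.$$

The off-diagonal frequencies of $S_\rho$ are the nonzero integers $3h(n-m)(n+m+h)$. By the divisor bound,
$$\int(S_\rho-\mu_\rho)^2\lesssim\sum_{h\in\mathcal H_\rho}r_h^2\le\rho.$$
With $\Omega_\rho=\{t:S_\rho(t)\ge2\mu_\rho\}$, we deduce
$$\int_{\mathbb T\times\Omega_\rho}|u_\rho|^4\le|\mathcal H_\rho|\int_{\Omega_\rho}S_\rho^2\lesssim1 .$$
On the other hand,
$$\sum_\rho|u_\rho|\mathbf 1_{t\notin\Omega_\rho}\le\sum_\rho(2|\mathcal H_\rho|\mu_\rho)^{1/2}\le2N^{1/2}.$$
So $|f_a|^2\le2\sum_\rho|u_\rho|\mathbf 1_{t\in\Omega_\rho}$ wherever $|f_a|\ge3N^{1/4}$. Taking fourth powers and integrating proves part 2.

### Part 3

For dyadic $\Lambda\in[2,N]$, let $m(\Lambda)\|a\|_2^8$ be the integral of $|f_a|^8$ over $\{\Lambda\le|f_a|^2/\|a\|_2^2<2\Lambda\}$. Smaller amplitudes contribute $O(\|a\|_2^p)$ to $I_p$. By (Q4), part 1 and Proposition 11,
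$$m(\Lambda)\lesssim\min\big(\Lambda,\ |S|^{1/2},\ N^{17/4}\Lambda^{-1/4}|S|^{-4}\big).$$
The geometric mean of the last two bounds, with weights $8/9$ and $1/9$, gives
$$m(\Lambda)\lesssim\min(\Lambda,\ N^{17/36}\Lambda^{-1/36})\le N^{17/37}.$$
This proves the eighth moment bound.

For $p=59/6$ we need $\Lambda^{11/12}m(\Lambda)\lesssim N^{11/12}$. If $\Lambda\le9N^{1/2}$, the left side is $\lesssim N^{17/36}\Lambda^{8/9}\ll N^{11/12}$. Otherwise $m(\Lambda)\lesssim1$ by part 2. Larger $p$ follow from $|f_a|\le N^{1/2}\|a\|_2$. ∎

## 6. Proof of Corollary 4

**(a)** Take $N=\lfloor n^{1/3}\rfloor$. The major arcs of [V2, §4.4] give the main term with a power saving [V2, Theorem 4.4]. On their complement, Weyl's inequality gives $|f|\lesssim N^{3/4}$. By Theorem 1, the minor arcs contribute $\lesssim N^{3/2+27/8}=N^{5-1/8}$.

**(b)** Put $g(x,t)=\sum_{|n|\le N}e(nx+n^3t)$. The number of solutions is $\int_{\mathbb T^2}\prod_ig(d_ix,c_it)$. Let $Q=N^{1/100}$, and take the major arcs
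$$x=u/r+\beta,\quad t=v/r+\alpha,\qquad r\le Q,\quad\gcd(u,v,r)=1,\quad|\beta|\le Q/N,\quad|\alpha|\le Q/N^3.$$
Outside these arcs every factor is $O(N^{1-1/400})$, by the simultaneous form of Weyl's inequality [Ba, Theorem 5.1]. By Hölder's inequality and Theorem 2, the minor arcs contribute
$$\lesssim N^{(s-17/2)(1-1/400)+9/2}\le N^{s-4-1/800}.$$

On the major arcs,
$$g(d_ix,c_it)=r^{-1}S(r;d_iu,c_iv)V(d_i\beta,c_i\alpha)+O(Q^2),$$
where $S$ and $V$ are the usual complete sum and oscillatory integral. The errors total $O(N^{s-5}Q^7)$. By [V2, Theorems 7.1 and 7.3],
$$S\ll r^{2/3+\varepsilon},\qquad V\ll N(1+N|\beta|+N^3|\alpha|)^{-1/3}.$$

By orthogonality, $\sum_{u,v\bmod r}|S(r;u,v)|^4$ is $r^2$ times the number of solutions of $3(x_1+x_2)(x_1-x_3)(x_2-x_3)\equiv0\pmod r$. It is therefore $O(r^{4+\varepsilon})$, and the $r$th term of the singular series is $O(r^{-(s-4)/3+\varepsilon})$.

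Hence the singular series and singular integral converge absolutely, and completing them costs $O(N^{s-4}Q^{-1/2})$. Their product gives $\mathcal C$. Given nonsingular local solutions, it is positive by Hensel's lemma and the implicit function theorem. ∎
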